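\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheoremstyle{headline}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{headline}
\newtheorem*{mainthm}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SOut}{SOut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
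\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On Wiegold's conjecture and the simple quotients of $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Aut(F_n)$ acts transitively on the generating $n$-tuples of the alternating group $A_m$ as soon as $n\ge C(\log\log m)^2$, and that the same holds for every non-abelian finite simple group with a proper subgroup of index $m$. This confirms Wiegold's conjecture for degrees up to $\exp\exp(c\sqrt n)$. It also shows that the finite simple quotients of $\SAut(F_n)$ in this range factor through $\SOut(F_n)$. The main step, which does not use the Classification of Finite Simple Groups, is that in every primitive action of a free group on $m$ points some free factor of rank $O((\log\log m)^2)$ is transitive.
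\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Wiegold from the 1970s (see the surveys \cite{Pak,Lub}) reads, in its usual strong form, as follows.
\begin{quote}
Let $G$ be a non-abelian finite simple group and let $n\ge3$. Then $\Aut(F_n)$ acts transitively on the set of epimorphisms $F_n\to G$.
\end{quote}
Equivalently, any two generating $n$-tuples of $G$ should be related by Nielsen moves.

The conjecture bears on the finite quotients of $\Aut(F_n)$ in two ways. First, the actions on sets of epimorphisms are the source of the congruence quotients of $\Aut(F_n)$, and in particular of the alternating quotients found by Gilman \cite{Gil}. Second, the conjecture predicts that every finite simple quotient of $\SAut(F_n)$, the subgroup of index $2$, kills the inner automorphisms. This prediction is essentially Lubotzky's \emph{baby Wiegold conjecture} \cite{Lub}, which says that $F_n$ has no characteristic finite simple quotient for $n\ge3$. For $n=2$ such quotients exist, by work of Chen--Lubotzky--Tiep \cite{CLT}.

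Most of the positive results concern groups of Lie type. The conjecture holds for $\PSL_2(p)$ by Gilman \cite{Gil}, for $\PSL_2(2^e)$ and the Suzuki groups by Evans \cite{Ev}, and for $\PSL_2(q)$ with $n\ge4$ by Garion \cite{Gar}. Avni--Garion \cite{AG} proved it when $n$ is large in terms of the Lie rank. Recently Hanany \cite{Han} showed that for fixed $n\ge3$ and $d$, only finitely many of the groups $\PSL_d(p)$ are characteristic quotients of $F_n$, and likewise for the other types.

These arguments rely on a bound on the dimension, and so do not apply to the alternating groups. The general method recorded in \cite{Pak} needs $n$ to exceed the size of every irredundant generating set, and for $A_m$ this size can be $m-2$ (see \cite{Whi}). On the other hand, Baumeister--Kielak--Pierro \cite{BKP}, in the course of determining the smallest non-abelian quotient of $\Aut(F_n)$, showed that the degree of an alternating quotient of $\SAut(F_n)$ is at least exponential in $n$. To learn anything about these quotients one therefore has to work with $n=O(\log m)$. We go a long way below this threshold.

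\begin{mainthm}[\ref{main}]
There is a constant $C$ with the following property. Let $G$ be a non-abelian finite simple group with a proper subgroup of index $m$, for instance $G=A_m$. If $n\ge C(\log\log m)^2$, then $\SAut(F_n)$ acts transitively on the set of epimorphisms $F_n\to G$.
\end{mainthm}

For alternating groups, $O((\log\log\log|G|)^2)$ generators thus suffice. The theorem does not settle Wiegold's conjecture, since $n$ still has to grow with $m$. We have made no attempt to obtain a reasonable value of $C$.

\begin{mainthm}[\ref{quotients}]
There is a constant $c>0$ with the following property. Let $n\ge4$, and let $G$ be a non-abelian finite simple group with a proper subgroup of index at most $\exp\exp(c\sqrt n)$.
\begin{enumerate}
\item Every epimorphism $\SAut(F_n)\to G$ factors through $\SOut(F_n)$.
\item $\Out(F_n)$ induces the full alternating or symmetric group on the set of all normal subgroups of $F_n$ with quotient $G$.
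\end{enumerate}
\end{mainthm}

The case of alternating groups follows from a theorem on arbitrary primitive groups.

\begin{mainthm}[\ref{primitive}]
There is a constant $C$ such that, whenever $F_n$ acts primitively on a set of $m\ge3$ points, some free factor of $F_n$ of rank at most $C(\log\log m)^2$ acts transitively.
\end{mainthm}

This is optimal up to the square, since rank $\log\log m$ can be necessary (Remark~\ref{sharp}).

\smallskip
Let us outline the proof. Pick a random generating tuple $(x_1,\dots,x_n)$ in a given Nielsen class, and consider the logarithm of the size of the orbits of $\langle x_1,\dots,x_k\rangle$. As this is at most $\log m$, it grows slowly, relative to its own size, over some long range of $k$. The partition into orbits is then commensurate with its translates by all later generators. In the spirit of the theorem of Schlichting \cite{Sch} and Bergman--Lenstra \cite{BL}, we look for an invariant object nearby.

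We approach it in $O(\log\log m)$ rounds. Each round uses $O(\log\log m)$ new generators and halves the rate of growth (Section~\ref{sec:fields}). A round consists of an entropy argument, which produces an approximate inclusion between partitions, followed by two lemmas on permutation groups (Section~\ref{sec:split}), which allow us to pass from an approximate inclusion to a bound on the partition it generates. Once the rate of growth is very small we apply a spectral gap (Proposition~\ref{gap}), which we derive from the Kazhdan constants of Kaluba--Kielak--Nowak \cite{KKN}. The idea of applying property (T) to Nielsen classes is due to Lubotzky--Pak \cite{LP}. For a primitive group the outcome is an orbit containing more than half of the points, and an extremal argument turns this into transitivity (Section~\ref{sec:prim}).

The numerical estimates are collected in the appendix.

\section{Preliminaries}

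\subsection{Notation}
Groups act on the left, and $\log$ is the natural logarithm. Random variables take finitely many values. We write $\Ent$ for Shannon entropy and $I$ for mutual information.

The cell of a partition $\cQ$ containing a point $\omega$ is denoted by $\cQ(\omega)$. If $\cQ$ is invariant under a transitive group, then its cells have equal size. Passing to a strictly coarser invariant partition therefore at least doubles this size.

An \emph{orbital} of a permutation group is an orbit on ordered pairs. A pair is \emph{split} by a group $P$ if its entries lie in different $P$-orbits.

\subsection{Nielsen moves and random tuples}
Let $G$ be a finite group. We identify epimorphisms $F_n\to G$ with generating tuples $x=(x_1,\dots,x_n)$. The \emph{Nielsen moves at $i$} replace $x_i$ by $x_ix_j^{\pm1}$ or $x_j^{\pm1}x_i$, where $j\ne i$, or by $x_i^{-1}$. The moves of the first two kinds are the \emph{transvections}, and they generate the action of $\SAut(F_n)$. The orbits of $\Aut(F_n)$ are the \emph{Nielsen classes}.

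Let $x$ be uniformly distributed on a Nielsen class.

\begin{dfn}
A random variable $D$, defined on the same probability space as $x$, is \emph{$j$-based} if $(\gamma x,D)$ has the same law as $(x,D)$ for every Nielsen move $\gamma$ at an index greater than $j$.
\end{dfn}

In particular, the law of $(x,D)$ is then unchanged when we permute the entries of index greater than $j$.

\begin{lem}\label{based}
Let $D$ be $j$-based.
\begin{enumerate}
\item If $j'\ge j$, and $D'$ is a function of $D$, of $x_1,\dots,x_{j'}$, and of independent randomness, then $(D,D')$ is $j'$-based.
\item Let $i>j$, and fix a set of indices not containing $i$. Given $(x,D)$, let $u$ be uniform in the subgroup generated by the entries with these indices. Then replacing $x_i$ by $ux_i$, or by $x_iu$, preserves the law of $(x,D)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), note that moves at indices greater than $j'$ fix $x_1,\dots,x_{j'}$. For (2), condition on $u$ and on all entries other than $x_i$, and write $u$ as a word in these entries. The replacement is then a product of moves at $i$, and these preserve the conditional law.
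\end{proof}

\subsection{A spectral gap}

\begin{thm}[Kaluba--Kielak--Nowak \cite{KKN}]\label{kkn}
There is $\kappa>0$ such that for all $s\ge6$ the Kazhdan constant of $\SAut(F_s)$ with respect to the transvections is at least $\kappa/\sqrt s$.
\end{thm}

Thus, in an orthogonal representation, a vector moved by at most $\delta$ by every transvection lies within $\delta\sqrt s/\kappa$ of the invariant vectors. We need a version with arbitrarily many further generators, which serve as parameters and are not moved.

\begin{prop}\label{gap}
There is an integer $s_0$ with the following property. Let $Y\subseteq\{1,\dots,n\}$ have $s_0$ elements, let $\Gamma$ be the group generated by the transvections at indices in $Y$, and let $O$ be a $\Gamma$-orbit of generating $n$-tuples of a finite group $G$. Let $v$ be a vector in a finite-dimensional orthogonal representation $V$ of $G$, and let $\bar v$ be its projection to $V^G$. Then for $i\in Y$ and $x$ uniform in $O$,
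\[
\E\langle x_iv,v\rangle\le\|\bar v\|^2+\tfrac1{10}\|v-\bar v\|^2 .
\]
\end{prop}
\begin{proof}
Let $Y=\{1,\dots,s\}$, with $s$ large in terms of $\kappa$. Let $S\le\Gamma$ be generated by the transvections involving only indices in $Y$; it is a quotient of $\SAut(F_s)$. For $i\in Y$ let $R_i$ be generated by the moves $x_i\mapsto x_ix_j$ with $j\notin Y$. The groups $R_i$ commute with each other and are conjugate under $S$. Since $S$ contains the inversion of any two entries with indices in $Y$, we have $\Gamma=\langle S,R_1\rangle$.

Consider the space of functions $O\to V$, with the norm given by the uniform probability measure, and with $\Gamma$ acting through $O$ only. Let $P$ be the projection onto the $S$-invariant functions. Let $Q_i$ be the projection onto the orthogonal complement of the $R_i$-invariant ones. We claim that
\begin{equation}\label{angle}
\|Q_1g\|\ge\tfrac12\|g\|\quad\text{for every $S$-invariant $g$ of mean zero.}
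\end{equation}
It suffices to consider a unit eigenvector $g$ of $PQ_1P$. Its eigenvalue $q$ is positive, because $g$ is not $\Gamma$-invariant. For every $i\in Y$ we have $PQ_ig=qg$ and $\|Q_ig\|^2=q$.

The diagonal subgroup of $R_1\times R_2$, which acts by $(x_1,x_2)\mapsto(x_1w,x_2w)$, is conjugate to $R_1$ under the move $x_2\mapsto x_2x_1^{-1}$. So the squared distance from $g$ to its invariants is $q$. These invariants are killed by $Q_1(1-Q_2)$ and by $Q_2(1-Q_1)$. Hence
\[
q\ge\|Q_1(1-Q_2)g\|^2+\|Q_2(1-Q_1)g\|^2=2q-2\langle Q_1g,Q_2g\rangle .
\]
It follows that $\zeta=\frac1s\sum_iQ_ig$ satisfies $\|\zeta\|^2\ge q/2$. A transvection in $S$ commutes with all but two of the $Q_i$, so it moves $\zeta$ by at most $4\sqrt q/s$. By Theorem~\ref{kkn},
\[
q^2=\|P\zeta\|^2\ge\frac q2-\frac{16q}{\kappa^2s}\ge\frac q4,
\]
which proves \eqref{angle}. For an arbitrary function $f$ we deduce
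\begin{equation}\label{poincare}
\|f-\E f\|\le\|f-Pf\|+2\|Q_1Pf\|\le3\|f-Pf\|+2\|Q_1f\| .
\end{equation}

For distinct $i,j\in Y$, the elements $x_i$, $x_i^{-1}$ and $x_i^{-1}x_j$ all have the law of $x_1$. In particular the operator $\E x_1$ on $V$ is symmetric. Let $v$ be a unit eigenvector, with eigenvalue $\mu$. Put $b=\E\|x_1v-v\|^2=2(1-\mu)$ and $f(x)=\frac1s\sum_{i\in Y}x_iv$. For $i\neq j$ we have $\E\langle v-x_iv,v-x_jv\rangle=b/2$, and so $\|v-f\|^2\ge b/2$.

A transvection in $S$ moves $f$ by at most $2\sqrt b/s$, and $\|Q_1f\|\le\sqrt b/s$. For large $s$, Theorem~\ref{kkn} and \eqref{poincare} therefore give $\|f-\E f\|^2\le b/20$. Hence
\[
(1-\mu)^2=\|v-\E f\|^2=\|v-f\|^2-\|f-\E f\|^2\ge\tfrac9{10}(1-\mu).
\]
Thus $\mu\le1/10$ or $\mu=1$. In the second case $v$ is fixed by the first entry of every tuple in $O$. It is then fixed by $x_1$ and by all $x_1x_j$, and so by $G$.
\end{proof}

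\begin{cor}\label{gapbased}
Let $x$ be uniform on a Nielsen class, and let $v\in V$ be a $j$-based random vector, where $j+s_0\le n$. Then for every $i>j$,
\[
\E\bigl(\|v\|^2-\langle x_iv,v\rangle\bigr)\ge\tfrac9{10}\,\E\|v-\bar v\|^2 .
\]
\end{cor}
\begin{proof}
Choose $Y\ni i$ among the indices greater than $j$, and condition on $v$ and on the $\Gamma$-orbit of $x$.
\end{proof}

\section{Orbitals which are rarely split}\label{sec:split}

A long cycle can be cut into many arcs by removing a tiny proportion of its edges. In this section we show that nothing of the kind happens when the pieces are orbits of a subgroup, or blocks in a large orbit.

The first lemma is an instance of the Brascamp--Lieb inequalities of Barthe--Cordero-Erausquin--Ledoux--Maurey \cite{BCLM}. We include the short proof, which follows their semigroup method.

\begin{lem}\label{heat}
Let a finite group $H$ act vertex-transitively on a connected graph with vertex set $X$, and let $P\le H$. Suppose that, for every edge $e$, the proportion of $h\in H$ such that $P$ splits $he$ is at most $\eta$. Then
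\[
\frac1{|X|}\sum_{a\in X}\log\frac{|X|}{|Pa|}\le\eta\log|X| .
\]
\end{lem}
\begin{proof}
Let $p_\tau$ be the law at time $\tau$ of the continuous-time walk which starts at a vertex $a$ and crosses each edge at rate $1$. For $\tau>0$,
\[
\frac{d}{d\tau}\Ent(p_\tau)=\sum_{\text{edges }\{b,c\}}\Phi(p_\tau(b),p_\tau(c)),\qquad\Phi(u,v)=(u-v)(\log u-\log v).
\]
For $h\in H$ let $p^h_\tau$ be the average of $p_\tau$ over $P^h=h^{-1}Ph$. It solves the same heat equation, so it satisfies the same identity, and only the edges split by $P^h$ contribute. These edges form a $P^h$-invariant set, and $\Phi$ is convex. Therefore
\[
\frac{d}{d\tau}\Ent(p^h_\tau)\le\sum_{\{b,c\}\text{ split by }P^h}\Phi(p_\tau(b),p_\tau(c)).
\]
As $\Phi\ge0$, the average of the right-hand side over $h$ is at most $\eta\frac d{d\tau}\Ent(p_\tau)$. Now integrate from $0$ to $\infty$, noting that $\Ent(p_0^h)=\log|Pha|$ and that $p_\tau$ tends to the uniform distribution.
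\end{proof}

\begin{lem}\label{sticky}
Let a finite group $H$ act transitively on a set $X$, and let $\ell\ge\max\{1,\log|X|\}$. Let $P\le H$ have an orbit $Y$ with $|Y|\ge(1-\beta)|X|$, where $\beta\le1/(96\ell)$, and let $\cB$ be a $P$-invariant partition of $Y$. For $a,b\in X$, let $\varphi(a,b)$ be the proportion of $h\in H$ such that $ha$ and $hb$ do not lie in a common cell of $\cB$.

If $\varphi(a,b)\le1/(24\ell)$, then $\varphi(a,b)\le2\beta$. The pairs with this property form an equivalence relation.
\end{lem}
\begin{proof}
The function $\varphi$ is symmetric, is at most $\beta$ on the diagonal, and satisfies the triangle inequality. So the second claim follows from the first.

Suppose that $\varphi=\varphi(a,b)$ satisfies $2\beta<\varphi\le1/(24\ell)$, and view the orbital $R$ of $(a,b)$ as a directed graph. Call a pair a \emph{switch} if its entries lie in two distinct cells of $\cB$. Since $\varphi>2\beta$, some pair in $R$ is a switch. Since $P$ is transitive on $Y$, at every point of $Y$ the proportion of out-neighbours outside its cell is at most $2\varphi$. The same holds for in-neighbours.

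Let $k=\lfloor2\ell\rfloor+1$, so that $2\varphi k\le1/4$. Let $a_0,\dots,a_k$ be the random walk on $R$ with uniform starting point. Fix $i<k$, and let $a'$ be a uniform out-neighbour of $a_i$, independent of the walk given $a_i$. Let $A$ be the event that $a_0$ and $a_k$ lie in a common cell. Run forwards or backwards from a point of $Y$, the walk leaves its cell with probability at most $2\varphi$ at each step. Hence
\[
\Pr\bigl(A\mid(a_i,a_{i+1})\text{ is a switch}\bigr)\le\tfrac14,\qquad
\Pr\bigl(A\mid(a_i,a')\text{ is a switch}\bigr)\ge\tfrac34 .
\]

For $e\in R$ and $c,d\in X$, consider the elements $h\in H$ for which $he$ is a switch. Let $\psi(c,e,d)\in[0,1]$ be the proportion of them for which $hc$ and $hd$ lie in a common cell. The number of elements considered does not depend on $e$, and the laws of
\[
(a_0,a_i,a_{i+1},a_k)\quad\text{and}\quad(a_0,a_i,a',a_k)
\]
are $H$-invariant. So the means of $\psi$ under these two laws are the two conditional probabilities above. The laws are therefore at total variation distance at least $1/2$.

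By Pinsker's inequality, the relative entropy of the first law with respect to the second is at least $1/2$. By the Markov property it equals
\[
I(a_{i+1};a_0,a_k\mid a_i)=\Ent(a_k\mid a_i)-\Ent(a_k\mid a_{i+1}).
\]
Summing over $i$ gives $\Ent(a_k\mid a_0)\ge k/2>\ell$, which is impossible.
\end{proof}

\section{Fields of partitions}\label{sec:fields}

Throughout this section $G$ is a transitive group of permutations of a set $\Omega$ of size $m$, and $x$ is uniform on a Nielsen class $\cO$ of generating $n$-tuples of $G$. We put
\begin{gather*}
\ell=\log m,\qquad r=2^{25},\qquad t=\lceil24\log_2\ell\rceil,\qquad n_0=r(25t+1)\lceil10\log\ell\rceil,\\
N=\lceil\ell^6\rceil,\quad M=2^{24t}N,\quad\varepsilon=\ell\,r^{r-t},\quad\theta=\ell^{-3},\quad\beta=\ell^{-4},\quad\eta=\ell^{-11}.
\end{gather*}
We assume that $\ell\ge2r^r$ and $n\ge n_0+s_0$. Note that $n_0=O((\log\log m)^2)$.

A \emph{level} is a positive multiple $j\le n_0$ of $r$. For a level $j$ let
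\[
H_j=\langle x_r,x_{2r},\dots,x_j\rangle,
\]
and let $\cP_j$ be the partition of $\Omega$ into $H_j$-orbits. We write $H=H_{n_0}$. The entries whose index is not divisible by $r$ are deliberately left out of these groups. Inside probabilities and expectations, $\omega$ denotes a uniform point of $\Omega$, independent of $x$ and of all families indexed by $\Omega$.

\subsection{Definitions}

\begin{dfn}
A \emph{field} of level $j$ is a $j$-based family $\cQ=(\cQ^\omega)_{\omega\in\Omega}$ of $H_j$-invariant partitions of $\Omega$, each refining $\cP_j$. It is \emph{local} if every cell of $\cQ^\omega$ outside $H_j\omega$ is a singleton. Its \emph{volume} and \emph{defect} are
\[
\vol\cQ=\E\log|\cQ^\omega(\omega)|,\qquad
\df\cQ=\Ent\bigl(\cQ^{z\omega}(z\xi)\bigm|x,\cQ,\omega\bigr),
\]
where $\xi$ is uniform in $\cQ^\omega(\omega)$, and $z=x_i$ for some $i>j$. The choice of $i$ does not matter.
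\end{dfn}

Given a field $\cQ$ of level $j$, we define a field $T\cQ$ of level $j+r$. With $y=x_{j+r}$, let $(T\cQ)^\omega$ be the finest $H_{j+r}$-invariant partition which is coarser than both $\cQ^\omega$ and $\cQ^{y\omega}$. Then $\vol T\cQ\ge\vol\cQ$, and $T\cQ$ is local if $\cQ$ is.

\begin{dfn}
A field $\cQ$ is \emph{$\Delta$-stable} if $\df\cQ\le\Delta$ and $\vol T^t\cQ-\vol\cQ\le\Delta$.
\end{dfn}

Our aim is to turn a $\Delta$-stable field into a $\Delta/2$-stable one, at a cost of $O(\Delta)$ in volume.

\subsection{Amplification}
The next lemma rests on the fact that conditioning on a few of a family of exchangeable variables makes the others nearly independent. This device is known as pinning, or correlation rounding \cite{Mon,RT}. We combine it with the observation that a common function of two nearly independent variables is nearly constant.

\begin{lem}\label{amplify}
Let $\cQ$ be a field of level $k$, let $K=k+rt\le n_0$, and let $\xi$ be uniform in $\cQ^\omega(\omega)$. There is a function $W$ of $(\cQ,\omega,\xi,x_1,\dots,x_K)$ such that, for $z=x_{K+1}$,
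\[
\Ent(W\mid x,\cQ,\omega)\le4\df\cQ,\qquad
\Ent\bigl((T^t\cQ)^{z\omega}(z\xi)\bigm|x,\cQ,\omega,W\bigr)\le\varepsilon .
\]
If $\cQ^\omega$ does not depend on $\omega$, then the function $W$ does not involve $\omega$.
\end{lem}
\begin{proof}
All entropies in this proof are conditional on $(x,\cQ,\omega)$. The triple $(\cQ,\omega,\xi)$ is $k$-based. For $0\le i\le t$ and $g\in G$ put
\[
L_i(g)=(T^i\cQ)^{g\omega}(g\xi).
\]
We construct functions $W_i$ of $(\cQ,\omega,\xi,x_1,\dots,x_{k+ri})$, starting with a constant $W_0$. We write $d_i=\Ent(L_i(z)\mid W_i)$, where $z$ is any entry of index greater than $k+ri$. Thus $d_0=\df\cQ\le\ell$.

Suppose that $W_i$ has been constructed, and let $j=k+ri$ and $p=\min\{i+2,r\}$. For $0\le q\le p$ put
\[
e_q=\Ent\bigl(L_i(x_{j+q+1})\bigm|W_i,L_i(x_{j+1}),\dots,L_i(x_{j+q})\bigr).
\]
Since $e_0=d_i$ and $e_p\ge0$, there is $q<p$ with $e_q-e_{q+1}\le d_i/p$. Let
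\[
W_{i+1}=\bigl(W_i,L_i(x_{j+1}),\dots,L_i(x_{j+q})\bigr).
\]
Then $\Ent(W_{i+1}\mid W_i)\le(i+1)d_i$.

Put $y=x_{j+r}$ and $z=x_{j+r+1}$. Both indices exceed $j+q$. We may permute the entries of index greater than $j+q$, and replace $y$ by $yz$, without changing $T^i\cQ$, $W_{i+1}$, or any joint law. Therefore
\[
I\bigl(L_i(z);L_i(yz)\bigm|W_{i+1}\bigr)=e_q-e_{q+1}\le d_i/p .
\]
The partition $(T^{i+1}\cQ)^{z\omega}$ is $y$-invariant, and is coarser than both $(T^i\cQ)^{z\omega}$ and $(T^i\cQ)^{yz\omega}$. So $L_{i+1}(z)$ is determined by $L_i(z)$, and also by $L_i(yz)$. It follows that $d_{i+1}\le d_i/p$.

Consequently $d_i\le2^{-i}d_0$ for all $i$, and $d_t\le r^{r-t}d_0\le\varepsilon$. We take $W=W_t$, whose entropy is at most $\sum_i(i+1)2^{-i}d_0\le4d_0$.
\end{proof}

Given a field $\cU$, call a triple $(a,b,c)\in\Omega^3$ \emph{good} if $b$ and $c$ lie in the same cell of $\cU^a$, and \emph{bad} otherwise.

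\begin{dfn}
A \emph{$\Delta$-seed} of level $K$ consists of a local field $\cU$ of level $K$ and of pointed sets $\xi^\omega\in Z^\omega\subseteq\Omega$, for $\omega\in\Omega$, all jointly $K$-based, such that
\begin{enumerate}
\item $\E\log|Z^\omega|\ge\vol\cU-5\Delta$, and
\item for $\xi'$ uniform in $Z^\omega$ and $z=x_{K+1}$, the triple $(z\omega,z\xi^\omega,z\xi')$ is bad with probability at most $\varepsilon$.
\end{enumerate}
\end{dfn}

We write $\sigma(j)=\E\log|H_j\omega|$.

\begin{lem}\label{seeds}
Let $k$ be a level, and let $K=k+rt\le n_0$.
\begin{enumerate}
\item If $\cQ$ is a $\Delta$-stable local field of level $k$, then there is a $\Delta$-seed of level $K$ with $\vol\cU\ge\vol\cQ$.
\item If $\sigma(K)-\sigma(k)\le\Delta$, then there is a $\Delta$-seed of level $K$ with $\vol\cU\ge\sigma(k)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\cU=T^t\cQ$. Choose $\xi^\omega$ uniformly in $\cQ^\omega(\omega)$, and let $Z^\omega$ be the set of points of $\cQ^\omega(\omega)$ which give the same value of $W$ as $\xi^\omega$, with $W$ as in Lemma~\ref{amplify}. Then
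\[
\E\log|Z^\omega|=\vol\cQ-\Ent(W\mid x,\cQ,\omega)\ge\vol\cQ-4\Delta\ge\vol\cU-5\Delta .
\]
The second condition holds because two independent samples of a random variable differ with probability at most its entropy.

(2) Apply Lemma~\ref{amplify} to the field with $\cQ^\omega=\cP_k$ for all $\omega$. Here $\xi$ is uniform in $\Omega$ and independent of $x$. With $y=x_{k+r}$,
\[
\df\cQ=\Ent\bigl(\cP_k(y\xi)\mid x,\cP_k(\xi)\bigr)\le\Ent\bigl(\cP_k(y\xi)\mid x,\cP_{k+r}(y\xi)\bigr)=\sigma(k+r)-\sigma(k)\le\Delta .
\]
Since $W$ does not involve $\omega$, its level sets inside the $H_k$-orbits form a partition of $\Omega$. Let $Z^\omega$ be the cell containing $\omega$, and let $\xi^\omega=\omega$. Let $\cU^\omega$ consist of the cell $H_K\omega$ and of singletons, so that $\vol\cU=\sigma(K)$. As $T^t\cQ$ refines $\cP_K$, the two conditions follow as in (1).
\end{proof}

\subsection{From seeds to stable fields}
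In this subsection we fix a $\Delta$-seed of level $K$, where $K+r(24t+2)\le n_0$, and we put $z=x_{K+1}$.

For each $\omega\in\Omega$ choose $\xi^\omega_1,\dots,\xi^\omega_N$ uniformly and independently in $Z^\omega$. We call $(z\omega,z\xi^\omega,z\xi_i^\omega)$ the \emph{sampled triples at $z\omega$}. Let $\cR^{z\omega}$ be the finest $H_{K+r}$-invariant partition which joins the last two entries of every good sampled triple at $z\omega$. If these entries are distinct, then they lie in $H_Kz\omega$, because $\cU$ is local. So $\cR$ is a local field of level $K+r$.

\begin{lem}\label{lower}
We have $\vol\cR\ge\vol\cU-5\Delta-\theta$.
\end{lem}
\begin{proof}
Let $C_i$ be the cell of $z\xi^\omega$ in the partition obtained from the first $i$ samples only. Consider the event that a further sample is good and has its last entry outside $C_i$. Its probability is non-increasing in $i$. Whenever it occurs the cell at least doubles, so it occurs at most $\log_2m\le2\ell$ times. Hence the proportion $\alpha$ of $zZ^\omega$ lying outside $C_N$ satisfies $\E\alpha\le2\ell/N+\varepsilon$.

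We have
\[
|\cR^{z\omega}(z\omega)|\ge|C_N|\ge\max\{1,(1-\alpha)|Z^\omega|\}.
\]
Treating the cases $\alpha\le1/2$ and $\alpha>1/2$ separately, we get $\log|C_N|\ge\log|Z^\omega|-2\ell\alpha$. Now use Lemma~\ref{numbers}(1).
\end{proof}

Call an orbital of $H$ \emph{tight} if $H_K$ splits at most a proportion $\eta$ of its pairs. Let $\cN$ be the partition of $\Omega$ generated by the tight orbitals. It is $H$-invariant, refines the partition into $H$-orbits, and depends only on $x$. Put
\[
\delta(\omega)=1-\frac{|H_K\omega\cap\cN(\omega)|}{|\cN(\omega)|}.
\]

\begin{lem}\label{giant}
For every $x$, the average of $\delta$ over $\Omega$ is at most $2\eta\ell^2$.
\end{lem}
\begin{proof}
On each $H$-orbit, $\cN$ is generated by at most $\log_2m\le2\ell$ tight orbitals. For a cell $X$ in this orbit, let $\eta_X$ be the sum, over these orbitals, of the proportion of their pairs in $X$ which are split by $H_K$. The average of $\eta_X$ is at most $2\eta\ell$.

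The stabiliser $H_X$ is transitive on $X$, and each of the chosen orbitals restricts to a single orbital of $H_X$. The orbits of $H_K\cap H_X$ on $X$ are the intersections of $X$ with $H_K$-orbits. Since $\delta\le-\log(1-\delta)$, Lemma~\ref{heat} shows that the average of $\delta$ over $X$ is at most $\eta_X\ell$.
\end{proof}

\begin{lem}\label{upper}
Let $0\le p\le24t$ and $\cS=T^p\cR$. Then
\begin{enumerate}
\item $\vol\cS\le\vol\cU+\theta$, and
\item $\df\cS\le\vol T\cS-\vol\cS+\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $J$ be the level of $\cS$. As an $H_J$-invariant partition, $\cS^\omega$ is generated by the last two entries of the good sampled triples at the points $w\omega$, where $w$ runs over $2^p$ fixed words in the generators of $H_J$. Call the sampled triples at these points \emph{relevant}. There are at most $M$ of them.

For a triple $\tau$, let $e(\tau)$ be the proportion of bad triples in the orbit $H\tau$. Given $x$, the seed and the samples, each point $w\omega$ is uniform in $\Omega$. Moreover $z$ is not among the generators of $H$, so by Lemma~\ref{based}(2) the second condition for a seed remains true with $uz$ in place of $z$, where $u$ is uniform in $H$. Hence
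\[
\E\,e(\tau)\le\varepsilon\quad\text{for each relevant }\tau.
\]
Let $A$ be the event that $e(\tau)\le\eta$ for all relevant $\tau$. It fails with probability at most $M\varepsilon/\eta$.

The last two entries of a good triple are not split by $H_K$. So on $A$ the last two entries of every relevant triple lie in a tight orbital. Let $\bar\cS$ be the finest $H$-invariant partition coarser than $\cS^\omega$. We have shown that $\bar\cS$ refines $\cN$ on $A$.

\smallskip
(1) Let $o=u\omega$, with $u$ uniform in $H$. Then $o$ is uniform in $\Omega$ and independent of $(x,\cU)$. For a relevant $\tau$, let $e_o(\tau)$ be the proportion of bad triples among those triples in $H\tau$ whose first entry is $o$. Its average over $u$ is $e(\tau)$. By Markov's inequality and Lemma~\ref{giant}, outside an event of probability at most
\begin{equation}\label{exception}
2M\varepsilon/\eta+2\eta\ell^2/\beta
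\end{equation}
the event $A$ holds, $e_o(\tau)\le\eta$ for all relevant $\tau$, and $\delta(o)\le\beta$. Assume that this is so.

Let $\tau$ be a good relevant triple whose last two entries are distinct, and let $R$ be the $H$-orbital of these entries. We claim that at each point of $H_Ko$, at least a proportion $1-\eta$ of the out-neighbours in $R$ lie in the same cell of $\cU^o$ as the point itself.

To see this, note that all three entries of $\tau$ lie in $Ho$. So the number $\nu$ of triples in $H\tau$ with first entry in $H_Ko$ equals the number with second entry in $H_Ko$. Since $e_o(\tau)\le\eta$ and $\cU^o$ is $H_K$-invariant, at least $(1-\eta)\nu$ triples of the first kind have their last two entries in a common cell of $\cU^o$. As $\cU$ is local, these triples are also of the second kind. Every pair in $R$ comes from the same number of triples, so the claim holds on average over $H_Ko$. It then holds at each point, because $H_K$ preserves $R$ and $\cU^o$.

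We apply Lemma~\ref{sticky} to the stabiliser $H_X$ of $X=\cN(o)$, with $P=H_K\cap H_X$ and $Y=H_Ko\cap X$, and with $\cB$ the restriction of $\cU^o$ to $Y$. By the claim, for every $R$ as above, the pairs of $R$ in $X$ satisfy $\varphi\le\eta+\beta\le1/(24\ell)$. These pairs generate the restriction of $\bar\cS$ to $X$. Hence $\varphi\le2\beta$ for any two points in a common cell of $\bar\cS$ in $X$.

By averaging, some cell of $\bar\cS$ in $X$ has at least a proportion $1-2\beta$ of its points in a single cell of $\cB$. The cells of $\bar\cS$ in $H\omega$ have equal size, and so do those of $\cU^o$ in $H_Ko$. Thus
\[
|\cS^\omega(\omega)|\le|\bar\cS(\omega)|\le\frac{|\cU^o(o)|}{1-2\beta}.
\]
Taking logarithms and expectations, we find that $\vol\cS-\vol\cU$ is at most $4\beta$ plus $\ell$ times the quantity \eqref{exception}. By Lemma~\ref{numbers}(2) this is at most $\theta$.

\smallskip
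(2) Let $y=x_{J+r}$, which lies in $H$, and let $\xi$ be uniform in $\cS^\omega(\omega)$. We first bound the probability $q$ that $H_J$ splits $(y\omega,y\xi)$. By Lemma~\ref{based}(2), $q$ is also the probability that $H_J$ splits $(yu\omega,yu\xi)$, where $u$ is uniform in $H_J$. Since $\xi\in H_J\omega$, each of the points $yu\omega$ and $yu\xi$ is uniform in $\Omega$, given $x$. On $A$ they lie in the same cell of $\cN$. If in addition $\delta<1/2$ at both points, then they lie in the same $H_K$-orbit. By Lemma~\ref{giant},
\[
q\le M\varepsilon/\eta+8\eta\ell^2 .
\]

Let $B=(T\cS)^\omega(\omega)$. The set $yB$ contains $y\xi$ and is a union of cells of $\cS^{y\omega}$. At most $|B|/|\cS^{y\omega}(y\omega)|$ of these cells lie in $H_Jy\omega$. Therefore
\[
\df\cS\le\E\log\frac{|B|}{|\cS^{y\omega}(y\omega)|}+q\log\frac eq+q\ell,
\]
where the middle term bounds the entropy of the event $y\xi\notin H_Jy\omega$. The first term is $\vol T\cS-\vol\cS$, and the rest is at most $\theta$ by Lemma~\ref{numbers}(3).
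\end{proof}

\begin{prop}\label{halving}
If $\Delta\ge4\theta$, then there is a $\Delta/2$-stable local field $\cQ'$, of level at most $K+r(24t+1)$, with $\vol\cQ'\ge\vol\cU-6\Delta$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lower} and \ref{upper}(1),
\[
\vol T^{24t}\cR-\vol\cR\le5\Delta+2\theta\le6\Delta .
\]
So for some $i<24$ the field $\cQ'=T^{it}\cR$ satisfies $\vol T^t\cQ'-\vol\cQ'\le\Delta/4$. By Lemma~\ref{upper}(2) its defect is at most $\Delta/4+\theta\le\Delta/2$. Its volume is at least $\vol\cR$.
\end{proof}

\subsection{The main result}

\begin{thm}\label{orbital}
Let $G$ be transitive of degree $m$, with $\log m\ge2r^r$, and let $n\ge n_0+s_0$. Every Nielsen class of generating $n$-tuples of $G$ contains a tuple $x$ with the following property: in some non-diagonal orbital of $G$, the proportion of pairs split by $\langle x_1,\dots,x_{n_0}\rangle$ is at most $1/(2\log m)$.
\end{thm}
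\begin{proof}
Apply Corollary~\ref{gapbased} to the basis vectors of $\R^\Omega$. It shows that $x_r$ fixes a given point with probability at most $1/m+1/10\le1/5$. So $\sigma(r)\ge\frac45\log2>\frac12$. Since $\sigma\le\ell$, there is a level $k\le r+25rt\log(2\ell)$ with
\[
\sigma(k+rt)-\sigma(k)\le\Delta_0:=\sigma(k)/24 .
\]

Lemma~\ref{seeds}(2) and Proposition~\ref{halving} give a $\Delta_0/2$-stable local field. We then apply Lemma~\ref{seeds}(1) and Proposition~\ref{halving} repeatedly, halving the parameter each time, until it drops below $4\theta$. There are at most $6\log\ell+1$ rounds, and each raises the level by at most $r(25t+1)$. So all levels which occur are at most $n_0$. The total loss of volume is at most $12\Delta_0$. We end with a local field $\cQ$, of level $j$ say, such that
\[
\vol\cQ\ge\sigma(k)/2\ge\tfrac14,\qquad\vol T\cQ-\vol\cQ\le4\theta .
\]

Write $B^\omega=\cQ^\omega(\omega)$. Define a $j$-based unit vector $f\in\R^{\Omega\times\Omega}$ by setting $f(a,b)=(m|B^a|)^{-1/2}$ if $b\in B^a$, and $f(a,b)=0$ otherwise. Let $y=x_{j+r}$. Both $yB^\omega$ and $B^{y\omega}$ are contained in $yC$, where $C=(T\cQ)^\omega(\omega)$. Hence
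\[
\frac{|yB^\omega\cap B^{y\omega}|}{\sqrt{|B^\omega||B^{y\omega}|}}\ge\frac{|B^\omega|}{|C|}+\frac{|B^{y\omega}|}{|C|}-1\ge1+\log\frac{|B^\omega|}{|C|}+\log\frac{|B^{y\omega}|}{|C|}.
\]
Taking expectations gives $\E\langle yf,f\rangle\ge1-8\theta$. Let $\bar f$ be the projection of $f$ to the $G$-invariant vectors. By Corollary~\ref{gapbased},
\[
\E\|f-\bar f\|^2\le9\theta=9\ell^{-3}.
\]

Suppose that the theorem fails. The function $f$ vanishes on pairs split by $H_j$. So in each non-diagonal orbital $R$ of $G$ it vanishes on more than a proportion $1/(2\ell)$ of the pairs. By the Cauchy--Schwarz inequality, $\|(f-\bar f)|_R\|^2\ge\|f|_R\|^2/(2\ell)$. Summing over $R$, and using $1-1/|B^\omega|\ge\log|B^\omega|/(2\ell)$, we get
\[
\E\|f-\bar f\|^2\ge\frac1{2\ell}\,\E\Bigl(1-\frac1{|B^\omega|}\Bigr)\ge\frac{\vol\cQ}{4\ell^2}\ge\frac1{16\ell^2}.
\]
This is a contradiction, since $\ell>144$.
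\end{proof}

\section{Primitive groups}\label{sec:prim}

For a primitive group, Theorem~\ref{orbital} and Lemma~\ref{heat} give an orbit containing more than half of the points. By the spectral gap, each further generator can shrink the complement of this orbit by a constant factor. Used directly, this would require $\log m$ generators. The next argument shows that the generators can be reused.

\begin{prop}\label{upgrade}
Let $x$ be a generating $n$-tuple of a group $G$ acting transitively on a set $\Omega$ of size $m\ge3$. Suppose that $\langle x_1,\dots,x_k\rangle$ has an orbit of size greater than $m/2$. Let $p=\lceil\log_2\log m\rceil$, and suppose that $n\ge k+2p+s_0+6$. Then $x$ is Nielsen equivalent to a tuple whose first $k+p+5$ entries generate a transitive group.
\end{prop}
\begin{proof}
If a subgroup $L$ has an orbit of size greater than $m/2$, let $D(L)$ be its complement and let $\nu(L)=|D(L)|/m$. Two sets of size greater than $m/2$ meet, so
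\begin{equation}\label{meet}
D(\langle L,g\rangle)\subseteq D(L)\cap gD(L)\quad\text{for all }g\in G.
\end{equation}
Suppose that $L$ is generated by an initial segment of the tuple, which is followed by at least $s_0$ entries. Apply Proposition~\ref{gap} to the indicator function of $D(L)$. After Nielsen moves on the later entries, the next entry $y$ satisfies
\begin{equation}\label{shrink}
\nu(\langle L,y\rangle)\le\nu(L)\bigl(\nu(L)+\tfrac1{10}\bigr).
\end{equation}
After five such steps we may assume that $L_0=\langle x_1,\dots,x_{k'}\rangle$, where $k'=k+5$, has $\nu(L_0)\le1/20$.

Consider the tuples in the Nielsen class which begin with $x_1,\dots,x_{k'}$. Let $\nu_j$ be the least value of $\nu$ on the groups generated by the first $k'+j$ entries of such a tuple. By \eqref{shrink} we have $\nu_{p+1}\le\frac3{20}\nu_p$. We will show that $\nu_p\le2\nu_{p+1}$, which forces $\nu_p=0$.

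Take a tuple attaining $\nu_{p+1}$. Let $L$ be generated by its first $k'+p+1$ entries, and let $y_1,\dots,y_p$ be the next $p$ entries. We choose $u_i\in L$ successively, and put $L_i=\langle L_{i-1},u_iy_i\rangle$. If $u$ is uniform in $L$, then a point outside $D(L)$ lies in $uy_iD(L_{i-1})$ with probability at most $2\nu(L_{i-1})$. By \eqref{meet}, we can therefore choose $u_i$ so that
\[
\nu(L_i)\le\nu_{p+1}+2\nu(L_{i-1})^2\le\max\{2\nu_{p+1},4\nu(L_{i-1})^2\}.
\]
As $\nu(L_i)$ is non-increasing, induction gives $\nu(L_p)\le\max\{2\nu_{p+1},\frac145^{-2^p}\}$. The second number is less than $1/m$, and $\nu(L_p)$ is an integer multiple of $1/m$. Hence $\nu(L_p)\le2\nu_{p+1}$.

Using Nielsen moves we can replace each $y_i$ by $u_iy_i$, and then place these $p$ entries directly after $x_{k'}$. So $\nu_p\le\nu(L_p)$, as required.
\end{proof}

\begin{thm}\label{primitive}
There is a constant $C$ such that, whenever $F_n$ acts primitively on a set of $m\ge3$ points, some free factor of $F_n$ of rank at most $C(\log\log m)^2$ acts transitively.
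\end{thm}
\begin{proof}
Let $G$ be the image of $F_n$. Any generating tuple of $G$ has a generating subtuple of length at most $\log_2|G|$. So, by enlarging $C$, we may assume that $\log m\ge2r^r$. We may also assume that $n>C(\log\log m)^2$, since otherwise $F_n$ itself will do.

Take the tuple and the orbital given by Theorem~\ref{orbital}. By primitivity the graph of this orbital is connected. By Lemma~\ref{heat}, with $\eta=1/(2\log m)$, the group $\langle x_1,\dots,x_{n_0}\rangle$ has an orbit of size at least $e^{-1/2}m>m/2$. Now apply Proposition~\ref{upgrade}. Since a Nielsen equivalence is a change of basis of $F_n$, this gives the desired free factor.
\end{proof}

\begin{rmk}\label{sharp}
The bound cannot be lowered to $o(\log\log m)$. Let $n$ be even. Let $Q$ be the tensor product of $n/2$ copies of the dihedral subgroup of order $8$ in $\GL_2(3)$. This is an extraspecial group of order $2^{n+1}$, acting irreducibly on a space $V$ of size $m=3^{2^{n/2}}$.

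The group $V\rtimes Q$ is primitive on $V$. It is generated by $n$ elements, because a generating $n$-tuple of $Q$ has $m^n$ lifts, and only $m$ of them lie in complements of $V$.

Let $L$ be a subgroup generated by $k$ elements. Then $L\cap V$ has index at most $2^{k+1}$ in $L$, and so has dimension at most $k2^{k+1}$. If $L$ is transitive then $m$ divides $|L|$, so $k2^{k+1}\ge2^{n/2}$. Thus $k\ge(1-o(1))\log_2\log m$.
\end{rmk}

\section{Simple groups and the conclusion}

We use three consequences of the Classification of Finite Simple Groups.
\begin{enumerate}
\item[(a)] A $6$-transitive group of degree $d$ contains $A_d$ (see \cite{Cam}).
\item[(b)] There is a constant $c_0$ such that a non-abelian, non-alternating simple group with a proper subgroup of index $m$ has order at most $m^{c_0\log m}$ (see \cite{Cam,Mar}).
\item[(c)] Every finite simple group is generated by two elements (see \cite{AsG}).
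\end{enumerate}

\begin{thm}\label{main}
There is a constant $C$ with the following property. Let $G$ be a non-abelian finite simple group with a proper subgroup of index $m$. If $n\ge C(\log\log m)^2$, then $\SAut(F_n)$ acts transitively on the set of epimorphisms $F_n\to G$.
\end{thm}
\begin{proof}
We first show that every generating $n$-tuple is Nielsen equivalent to one whose first $n-2$ entries generate $G$. This is clear if $n\ge\log_2|G|+2$. So, by enlarging $C$, we may ignore finitely many groups $G$.

Suppose that $G=A_d$, so that $13\le d\le m$. The action of $G$ on the $6$-element subsets of $\{1,\dots,d\}$ is primitive, of degree at most $m^6$. By Theorem~\ref{primitive}, a free factor of rank $O((\log\log m)^2)$ is transitive on these subsets. By the theorem of Livingstone--Wagner \cite{LW}, a group of degree $d$ which is transitive on $k$-element subsets, where $5\le k\le d/2$, is $k$-transitive. By (a), the free factor maps onto $G$.

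Suppose that $G$ is not alternating. By (b) we have $\log\log|G|=O(\log\log m)$. Apply Theorem~\ref{orbital} to the left regular action of $G$, and let $P=\langle x_1,\dots,x_{n_0}\rangle$. The orbital has the form $\{(a,ag):a\in G\}$ with $g\ne1$, and $P$ splits $(a,ag)$ precisely when $aga^{-1}\notin P$. So the orbitals of all conjugates of $g$ have the same proportion of split pairs. Their union is a connected graph, since $G$ is simple. Lemma~\ref{heat} gives $|P|\ge e^{-1/2}|G|>|G|/2$, and so $P=G$.

The rest of the argument is standard. By (c) we may fix a generating pair $a,b$ of $G$. Using the first $n-2$ entries, we change the last two into $a$ and $b$. Using these, we change the others into $1$. So there is only one Nielsen class. Finally, $(1,\dots,1,a,b)$ is fixed by the inversion of its first entry, so its orbits under $\Aut(F_n)$ and $\SAut(F_n)$ coincide.
\end{proof}

\begin{rmk}
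For $G=A_m$ the Classification is not needed. By a theorem of Wielandt (see \cite[Section 5.5]{DM}), a group of degree $m$ which does not contain $A_m$ is at most $O(\log m)$-transitive. One can therefore use the action on subsets of size $O(\log m)$. This changes the double logarithm of the degree only by a bounded factor.
\end{rmk}

\begin{thm}\label{quotients}
There is a constant $c>0$ with the following property. Let $n\ge4$, and let $G$ be a non-abelian finite simple group with a proper subgroup of index at most $\exp\exp(c\sqrt n)$.
\begin{enumerate}
\item Every epimorphism $\SAut(F_n)\to G$ factors through $\SOut(F_n)$.
\item $\Out(F_n)$ induces the full alternating or symmetric group on the set of all normal subgroups of $F_n$ with quotient $G$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $c=C^{-1/2}$, with $C$ as in Theorem~\ref{main}.

(1) Let $\phi$ be such an epimorphism, and let $\pi$ be its restriction to $\Inn(F_n)\cong F_n$. Suppose that $\pi$ is non-trivial. Then it is surjective, since $G$ is simple. For $\alpha\in\SAut(F_n)$, the map $\pi\circ\alpha$ is $\pi$ followed by conjugation by $\phi(\alpha)$. By Theorem~\ref{main}, all generating $n$-tuples of $G$ are therefore conjugate. This is false, since some of them have a trivial first entry and others do not.

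(2) Gilman \cite{Gil} proved that if $n\ge4$ and $G$ is generated by $n-2$ elements, then $\Out(F_n)$ induces the alternating or symmetric group on at least one of its orbits on this set. By Theorem~\ref{main} there is only one orbit.
\end{proof}

\appendix
\section{Computations}

\begin{lem}\label{numbers}
With the notation of Section~\ref{sec:fields}, and for $\ell\ge2r^r$, the following hold.
\begin{enumerate}
\item $4\ell^2/N+2\ell\varepsilon\le\theta$.
\item $4\beta+\ell\,(2M\varepsilon/\eta+2\eta\ell^2/\beta)\le\theta$.
\item If $0\le q\le M\varepsilon/\eta+8\eta\ell^2$, then $q\log(e/q)+q\ell\le\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $r=2^{25}$ and $2^t\ge\ell^{24}$, we have
\[
M\varepsilon\le2\ell^6\cdot2^{24t}\cdot\ell\,r^r2^{-25t}\le2r^r\ell^{-17}\le\ell^{-16}.
\]
In particular $M\varepsilon/\eta\le\ell^{-5}$. The left-hand side of (1) is at most $4\ell^{-4}+2\ell^{-15}$, and that of (2) is at most $8\ell^{-4}$. In (3) we have $q\le2\ell^{-5}$, so the left-hand side is at most $2\ell^{-5}(1+5\log\ell+\ell)\le4\ell^{-4}$. Each of these is less than $\theta=\ell^{-3}$.
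\end{proof}

\end{document}
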